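\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\newtheorem{Example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Leb}{\mathcal L}
\newcommand{\Ext}{\mathcal E}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Fourier frames on hypersurfaces]{On Fourier frames of absolutely continuous measures on hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fourier frames, Gauss map, singular measures, surface measures, X-ray transform.}
\subjclass[2020]{Primary 42C15; Secondary 42B10, 28A75.}

\begin{abstract}
Lai proved that a compactly supported absolutely continuous measure on $\R^n$ admits a Fourier frame exactly when its density is bounded above and below on its support. We extend this characterization from $\R^n$ to curved hypersurfaces in $\R^{n+1}$. Under a mild regularity assumption in the curved case, $\varphi\,d\sigma$ admits a Fourier frame if and only if a single homogeneous measure projects onto almost every tangent plane with density comparable to $1/\varphi$. As a consequence, the surface measure of a compact Lipschitz domain with nonvanishing Gaussian curvature admits a Fourier frame if and only if its normal directions contain no great circle. We also show that the surface measure of a closed smooth hypersurface never admits a Fourier frame, while some equivalent measure always does.
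\end{abstract}

\maketitle

\section{\bf Introduction}

A countable family $\{e_i\}$ in a Hilbert space $H$ is a \textit{frame} with \textit{bounds} $0<A\le B<\infty$ if
\begin{equation}\label{frame}
A\|f\|^2\le\sum_i|\langle f,e_i\rangle|^2\le B\|f\|^2\qquad(f\in H).
\end{equation}
The notion goes back to Duffin and Schaeffer \cite{DS}. A finite positive measure $\mu$ on a Euclidean space \textit{admits a Fourier frame} if $\{e^{2\pi i\lambda\cdot x}\}_{\lambda\in\Lambda}$ is a frame of $L^2(\mu)$ for some set $\Lambda$.

For absolutely continuous measures the existence problem is solved. Lai \cite[Theorem 1.1]{Lai} proved that a compactly supported measure $d\mu=\varphi\,dx$ on $\R^n$ admits a Fourier frame if and only if $\varphi$ lies between two positive constants $\mu$-almost everywhere. The assumption of compact support was removed by Dutkay and Lai \cite{DL} for the necessity, and by Nitzan, Olevskii and Ulanovskii \cite{NOU} for the sufficiency. Lai also asked for a classification of singular measures \cite[Q3]{Lai}. For recent progress on Cantor measures, see \cite{DLT}.

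Another basic class of singular measures consists of those with a density on a hypersurface. Lev \cite{Lev} observed that frames can be lifted to graphs, so that a small spherical cap admits one. Iosevich, Lai, Liu and Wyman \cite{ILLW} proved that the boundary of a polytope admits a Fourier frame, and that the boundary of a smooth convex body with positive curvature does not. Chen and Liu \cite{CL} extended the negative result to hemispheres and to closed hypersurfaces with nonvanishing Gaussian curvature. Most recently, Fan and Liu \cite{FL} obtained it for two classes of hypersurfaces whose normals cover a neighborhood of an equator. These are the convex hypersurfaces of finite type with at most one vanishing principal curvature at each point, and the halves of centrally symmetric hypersurfaces with nonvanishing curvature. These theorems concern the unweighted surface measure. As far as we know, no necessary and sufficient condition has been found, either for densities on the circle or for domains on the sphere.

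\medskip

In this paper we give such a condition. Let $M\subset\R^{n+1}$, $n\ge1$, be a smooth embedded hypersurface with surface measure $\sigma$. Let $N(x)$ be a unit normal at $x$, whose sign will never matter, and let $T_x=N(x)^\perp$. For $v$ in the unit sphere $S^n$, let $P_v$ be the orthogonal projection onto $v^\perp$, and put $P_x=P_{N(x)}$. We write $P_v\nu$ for the image of a measure $\nu$ under $P_v$, and $\Leb$ for $n$-dimensional Lebesgue measure. A finite positive measure $\rho$ on $S^n$ generates a measure $\nu_\rho$ on $\R^{n+1}$, homogeneous of degree $n$, by
$$
\int F\,d\nu_\rho=\int_{S^n}\int_0^\infty F(r\omega)\,r^{n-1}\,dr\,d\rho(\omega).
$$

Throughout, $d\mu=\varphi\,d\sigma$ is a finite nonzero positive measure. A point $x\in M$ is \textit{regular} if the Gaussian curvature at $x$ is nonzero and $\varphi$ has a positive essential lower bound on some neighborhood of $x$. No uniformity in $x$ is required. We call $\mu$ \textit{regular} if $\mu$-almost every point is regular. If the curvature is nonzero almost everywhere, this covers every density that is lower semicontinuous or continuous almost everywhere. Our main result is the following.

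\begin{theorem}\label{main}
Let $d\mu=\varphi\,d\sigma$ have compact support in $M$. Suppose that $M$ is a hyperplane or that $\mu$ is regular. Then $\mu$ admits a Fourier frame if and only if there are a finite positive measure $\rho$ on $S^n$ and constants $0<A\le B<\infty$ such that
\begin{equation}\label{T}
A\,\Leb\ \le\ \varphi(x)\,P_x\nu_\rho\ \le\ B\,\Leb\quad\text{on }T_x,\qquad\text{for $\mu$-almost every }x.
\end{equation}
\end{theorem}

On a hyperplane $P_x$ does not depend on $x$. Condition \eqref{T} then says that $\varphi$ is bounded above and below, and the statement is Lai's theorem. The new content is the curved case, in both directions.

To see what \eqref{T} says about $\varphi$, introduce the potential
$$
V_\rho(v)=\int_{S^n}\frac{d\rho(\omega)}{|P_v\omega|^{n}}=n\,\nu_\rho\{\xi:|P_v\xi|\le1\}\ \ge\ \rho(S^n).
$$
Evaluating \eqref{T} on the unit ball gives
\begin{equation}\label{pot}
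1/\varphi(x)\asymp V_\rho(N(x))\qquad\text{for $\mu$-almost every }x,
\end{equation}
where $\asymp$ means that the ratio lies between two positive constants. So the upper bound on $\varphi$ in Lai's theorem persists. The lower bound is replaced by a restriction on how $\varphi$ may vanish. For plane curves this is the only restriction.

\begin{Cor}\label{curve}
Let $n=1$ and let $\mu$ be as in Theorem \ref{main}. Let $\tau(x)$ be a unit tangent vector at $x$. Then $\mu$ admits a Fourier frame if and only if, for some finite positive measure $\rho$ on $S^1$,
$$
\frac1{\varphi(x)}\asymp\int_{S^1}\frac{d\rho(\omega)}{|\omega\cdot\tau(x)|}\qquad\text{for $\mu$-almost every }x.
$$
\end{Cor}

For densities that are bounded below, the criterion becomes geometric in all dimensions. Write $N^\pm(F)=\{\pm N(x):x\in F\}$. A \textit{great circle} is the intersection of $S^n$ with a two-dimensional subspace.

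\begin{theorem}\label{domain}
Let $K\subset M$ be the compact closure of a nonempty open subset of $M$ with Lipschitz (possibly empty) boundary, and suppose that the Gaussian curvature does not vanish on $K$. Let $\varphi$ vanish outside $K$ and have a positive essential lower bound on $K$. Then $\mu$ admits a Fourier frame if and only if $\varphi\in L^\infty(\sigma)$ and $N^\pm(K)$ contains no great circle.
\end{theorem}

The next theorem has no hypothesis of curvature, convexity or finite type. Its first part contains the nonexistence theorems for surface measures quoted above.

\begin{theorem}\label{closed}
Let $M$ be any smooth hypersurface.

(i) Suppose that $\varphi$ has a positive essential lower bound on an open set $O\subset M$, and that $N^\pm(O)$ contains almost every point of a neighborhood of some great circle. Then $\mu$ admits no Fourier frame. In particular, if $M$ is closed (compact without boundary), then $\sigma$ admits no Fourier frame.

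(ii) If $M$ is closed, then $|e\cdot N(x)|\,d\sigma(x)$ admits a Fourier frame for every $e\in S^n$. For almost every $e$, this measure is equivalent to $\sigma$.
\end{theorem}

\begin{Cor}\label{sphere}
Let $\alpha>-1$. On the sphere $S^n$, and also on the hemisphere $\{x_{n+1}\ge0\}$, the measure $|x_{n+1}|^\alpha d\sigma$ admits a Fourier frame if and only if $\alpha=1$.
\end{Cor}

The paper is organized as follows. Section 2 relates weighted Fourier integrals to the X-ray transform of the weight. Theorem \ref{main} is proved in Section 3, and the other statements are deduced in Section 4. Section 5 contains an example and some open questions.

\section{\bf General results on weights}

We write $X\lesssim Y$ for $X\le CY$. An unmarked norm is that of $L^2(\sigma)$ or $L^2(\R^n)$. For a weight $W\ge0$ on $\R^{n+1}$, put
$$
Q_W(g)=\int|\widehat{g\,d\sigma}(\xi)|^2W(\xi)\,d\xi,\qquad XW(v,\eta)=\int_\R W(\eta+tv)\,dt\quad(\eta\in v^\perp).
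$$
The X-ray transform $XW(v,\cdot)$ is the density of $P_v(W\,d\xi)$. We first note that it is enough to construct a frame measure in the sense of Dutkay, Han and Weber \cite{DHW}.

\begin{Prop}\label{disc}
Suppose that $W\ge0$ is locally integrable and that $Q_W(g)\asymp\int|g|^2\varphi^{-1}d\sigma$ for $g\in L^2(\{\varphi>0\},\varphi^{-1}d\sigma)$. Then $\mu$ admits a Fourier frame.
\end{Prop}

\begin{proof}
We use the theorem of Freeman and Speegle \cite[Theorem 1.3]{FS}. It concerns a bounded measurable map $\Psi$ from a $\sigma$-finite measure space with measurable singletons into a separable Hilbert space. If $\int|\langle f,\Psi(t)\rangle|^2dt\asymp\|f\|^2$, then $\{\Psi(t_i)\}$ is a frame for some sequence $(t_i)$, possibly with repetitions.

Taking $g=f\varphi$, we can apply this to $\Psi(\xi)=e^{2\pi i\xi\cdot x}\in L^2(\mu)$ and the measure $W\,d\xi$. All exponentials have the same norm, so the upper frame bound limits the number of repetitions of a frequency. We therefore still have a frame after deleting the repetitions.
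\end{proof}

\begin{Lem}\label{vanish}
If $V_\rho$ is essentially bounded on an open set $O\subset S^n$, then $\rho(O\cup-O)=0$.
\end{Lem}

\begin{proof}
We have $\int_O|P_v\omega|^{-n}dv=\infty$ for $\omega\in O\cup-O$. Apply Tonelli's theorem to $\int_OV_\rho$.
\end{proof}

The idea that $XW$ should control $Q_W$ underlies the conjectures of Stein and of Mizohata and Takeuchi; see \cite{BGNO} for a phase-space account. For general weights it is false, as Cairo \cite{Ca} showed. We will only use it for smooth weights at high frequency. For $R\ge2$, call a smooth $W\ge0$ \textit{$R$-admissible} if it is supported in $\{R/2\le|\xi|\le2R^4\}$ and
$$
|\nabla^lW(\xi)|\le R^{1/20}|\xi|^{-1-l},\qquad0\le l\le n+2.
$$

A \textit{patch} is a set $\gamma(D)\subset M$ where $D\subset\R^n$ is a closed ball and, after a rigid motion, $\gamma(y)=(y,\psi(y))$ with $\psi\in C_c^\infty(\R^n)$ and $|\nabla\psi|\le1$. Every point of $M$ has a patch as a neighborhood. Put $j=(1+|\nabla\psi|^2)^{1/2}$ and $v(y)=(-\nabla\psi(y),1)/j(y)$. To a function $g$ supported in the patch we associate $G=j\cdot(g\circ\gamma)$ on $D$, extended by zero. Then
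$$
\widehat{g\,d\sigma}(\xi)=\Ext G(\xi):=\int G(y)e^{-2\pi i\xi\cdot\gamma(y)}dy,\qquad|g|^2d\sigma=|G|^2j^{-1}dy.
$$
The image of $W\,d\xi$ under $D\gamma(z)^T$ has density
\begin{equation}\label{symbol}
p_W(z,\eta)=\int W(\eta-t\nabla\psi(z),t)\,dt=\frac{XW(v(z),\tilde\eta)}{j(z)},
\end{equation}
where $\tilde\eta=P_{v(z)}(\eta,0)$ satisfies $|\eta|/\sqrt2\le|\tilde\eta|\le|\eta|$.

Fix a real even $h\in C_c^\infty(\R^n)$, supported in the unit ball, with $\|h\|=1$. Let $h_R(y)=R^{n/8}h(R^{1/4}y)$ and
$$
S_RG(z,\eta)=\int h_R(y-z)G(y)e^{-2\pi i\eta\cdot y}dy.
$$
By Plancherel's theorem,
\begin{equation}\label{marg}
\int|S_RG|^2d\eta=h_R^2*|G|^2,\qquad\int|S_RG|^2dz=\kappa_R*|\widehat G|^2,
\end{equation}
where $\kappa_R=|\widehat{h_R}|^2$. This is an even probability density with mass $O(R^{-1})$ outside the ball of radius $R^{1/2}/2$.

A \textit{partition} of a compact set $K\subset M$ is a finite family of real functions $\chi_i\in C_c^\infty(\R^{n+1})$ such that $\sum\chi_i^2=1$ on $K$ and each $K\cap\supp\chi_i$ lies in a patch. The next proposition is a form of the wave packet approximation of C\'ordoba and Fefferman \cite{CF}. We give a direct proof.

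\begin{Prop}\label{packet}
Let $W$ be $R$-admissible.

(i) If $\{\chi_i\}$ is a partition of $K$ and $g\in L^2(K,\sigma)$, then
$$
\Big|Q_W(g)-\sum_iQ_W(\chi_ig)\Big|\le CR^{-1/6}\|g\|^2.
$$

(ii) If $g\in L^2(\sigma)$ is supported in a patch, then
$$
\Big|Q_W(g)-\iint p_W|S_RG|^2\,dz\,d\eta\Big|\le CR^{-1/6}\|g\|^2.
$$
Moreover, $|p_W(z,\eta)-p_W(y,\eta)|\le CR^{1/12}|z-y|$.

The constants depend on $K$, the partition and the patch, but not on $W$ or $R$.
\end{Prop}

\begin{proof}
Put $\Delta=R^{1/20}$ and $s=R^{-1/4}$. Split $W$ smoothly into $O(\log R)$ pieces supported where $|\xi|\asymp2^m\gtrsim R$. Integrating by parts $n+2$ times, we get $|\widehat W(u)|\lesssim k_0(|u|)$ and $|\nabla\widehat W(u)|\lesssim k_1(|u|)$, where
$$
k_l(r)=\Delta\sum_m2^{m(n+l)}(1+2^mr)^{-n-2}.
$$
These functions are decreasing, and
\begin{equation}\label{moments}
\int_{\R^n}|y|k_0(|y|)\,dy\lesssim\Delta/R,\qquad\int_{\R^n}|y|k_1(|y|)\,dy\lesssim\Delta\log R.
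\end{equation}

The form $Q_W$ has kernel $\widehat W(x-x')$. So the difference in (i) has kernel
$$
\widehat W(x-x')\Big(1-\sum_i\chi_i(x)\chi_i(x')\Big)=O\big(|x-x'|k_0(|x-x'|)\big).
$$
Since $\sigma(K\cap B(x,r))\lesssim r^n$, Schur's test bounds the difference by $C\Delta R^{-1}\|g\|^2$.

As a form in $G$, the double integral in (ii) has kernel
$$
\int h_R(y-z)h_R(y'-z)\,\widehat W\big(D\gamma(z)(y-y')\big)\,dz,
$$
while $Q_W$ has kernel $\widehat W(\gamma(y)-\gamma(y'))$. We have
$$
\Big|1-\int h_R(y-z)h_R(y'-z)\,dz\Big|\lesssim|y-y'|/s.
$$
If $|y-z|,|y'-z|\le s$, then $\gamma(y)-\gamma(y')$ and $D\gamma(z)(y-y')$ both have $y-y'$ as their first $n$ coordinates, and their last coordinates differ by $O(s|y-y'|)$. Hence, with $r=|y-y'|$, the two kernels differ by $O(s^{-1}rk_0(r)+srk_1(r))$. By \eqref{moments} and Schur's test, the error is
$$
O\big(\Delta(sR)^{-1}+s\Delta\log R\big)\|G\|^2=O(R^{-1/6})\|g\|^2.
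$$
Finally, differentiating \eqref{symbol} gives
$$
|\nabla_zp_W|\lesssim\Delta\int_{|t|\le2R^4}\frac{dt}{\max(|t|,R/2)}\lesssim\Delta\log R\lesssim R^{1/12}.\qedhere
$$
\end{proof}

Our last tool is a logarithmically averaged variant of an asymptotic formula of Agmon and H\"ormander \cite{AH}. The averaging yields an upper bound that is uniform in $g$.

\begin{Prop}\label{fill}
Let $K\subset M$ be compact, let $f\ge0$ be a smooth even function on $S^n$, and let $0\le\theta\in C_c^\infty(1,2)$ have integral $1/2$. Put
$$
W^f_R(\xi)=\frac{f(\xi/|\xi|)}{|\xi|\log R}\,\theta\Big(\frac{\log|\xi|}{\log R}\Big),
$$
and let $F_R$ be the positive operator on $L^2(K,\sigma)$ with quadratic form $Q_{W_R^f}$. Regard $f\circ N$ as a multiplication operator. Then, as $R\to\infty$, we have $F_R\le f\circ N+o(1)$, and $F_R\to f\circ N$ strongly.
\end{Prop}

\begin{proof}
The weight is $R$-admissible for large $R$. Fix $L>1$ and consider a line $\xi=\eta+tv$ with $\eta\perp v$. The part $|t|\le L|\eta|$ contributes $O(L/\log R)$ to $XW_R^f(v,\eta)$. On the two remaining half-lines, $\xi/|\xi|$ is within $O(1/L)$ of $\pm v$, and $|dt|=(1+O(1/L))\,d|\xi|$. So they contribute at most $f(v)+O(1/L)$. If $|\eta|\le R^{1/2}$ and $R$ is large, then $|\xi|$ runs through all of $[R,R^2]$ on both half-lines, and their contribution equals $f(v)+O(1/L)$. As $L$ is arbitrary,
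$$
XW_R^f(v,\eta)\le f(v)+o(1)
$$
uniformly in $(v,\eta)$, and $XW_R^f(v,\eta)=f(v)+o(1)$ uniformly for $|\eta|\le R^{1/2}$.

By Proposition \ref{packet}, \eqref{symbol} and \eqref{marg}, the inequality gives $F_R\le f\circ N+\varepsilon_R$ for some $\varepsilon_R\to0$. For fixed $G$, \eqref{marg} shows that $\iint_{|\eta|>R^{1/2}}|S_RG|^2\to0$. Hence $\langle F_Rg,g\rangle\to\int(f\circ N)|g|^2d\sigma$ for every $g$. The operators $f\circ N+\varepsilon_R-F_R$ are therefore positive and uniformly bounded, and their quadratic forms tend to zero. So they tend to zero strongly.
\end{proof}

\section{\bf Proof of Theorem \ref{main}}

We prove each direction in a slightly more general form. The necessity does not require compact support.

\begin{theorem}\label{nec}
If a regular measure $\mu$ admits a Fourier frame with bounds $A,B$, then \eqref{T} holds with the same $A,B$ for some finite positive measure $\rho$.
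\end{theorem}

\begin{proof}
Let $\Lambda$ be the set of frequencies. Around any regular point there is a patch $\gamma(D)$, with $D$ centered at $0$, such that the point is $\gamma(0)$ and $\nabla\psi(0)=0$. We take $D$ so small that $\nabla\psi$ is a diffeomorphism on a neighborhood of $D$ and $q=1/(j\cdot\varphi\circ\gamma)$ is essentially bounded on $D$. Applying \eqref{frame} to $f=g/\varphi$ gives
\begin{equation}\label{local}
A\int|G|^2q\le\sum_{\lambda\in\Lambda}|\Ext G(\lambda)|^2\le B\int|G|^2q\qquad(G\in L^2(D)).
\end{equation}

\smallskip
\noindent\textit{Step 1: construction of $\rho$.} In one such patch, let $G$ be the indicator of a ball of radius $c/R$, with $c$ small. Then $|\Ext G|\gtrsim R^{-n}$ on $B(0,R)$, so \eqref{local} gives $\#(\Lambda\cap B(0,R))\lesssim R^n$ for $R\ge1$. Thus the measures $\nu_R=R^{-n}\sum_{\lambda\in\Lambda}\delta_{\lambda/R}$ satisfy
\begin{equation}\label{growth}
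\nu_R(B(0,t))\lesssim t^n\qquad(t,R\ge1).
\end{equation}
Choose $T_k\to\infty$ so that the logarithmic averages
$$
\frac1{\log T_k}\int_1^{T_k}\nu_R\,\frac{dR}R
$$
converge vaguely to a locally finite measure $\nu$. For $F\in C_c(\R^{n+1})$ and $t>0$, we have $\int F(\xi/t)\,d\nu_R=t^n\int F\,d\nu_{tR}$. Replacing $R$ by $tR$ does not change the limit of the averages. So $\nu$ is homogeneous of degree $n$, that is, $\nu=\nu_\rho$ for a finite measure $\rho$. This measure does not depend on a patch, and it remains to prove \eqref{T} almost everywhere near an arbitrary regular point.

\smallskip
\noindent\textit{Step 2: frequencies near the normal.} Take a patch as above, and $\chi\in C_c^\infty(\operatorname{int}D)$ equal to $1$ on an open ball $D_1$ centered at $0$. Choose $\beta>0$ with $\overline{B(0,\beta)}\subset\nabla\psi(D_1)$, and let $\Gamma=\{(\xi',\xi_{n+1}):|\xi'|\le\beta|\xi_{n+1}|\}$. For nonzero $\xi\in\Gamma$, the phase $\xi\cdot\gamma$ has exactly one critical point in $D$. It is nondegenerate and lies in $D_1$. By stationary phase \cite[Chapter VIII]{St},
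\begin{equation}\label{decay}
|\Ext\chi(\xi)|\lesssim(1+|\xi|)^{-n/2}\qquad(\xi\in\R^{n+1}),
\end{equation}
and the reverse inequality holds for large $\xi\in\Gamma$. Hence, as in \cite{ILLW,CL}, \eqref{local} gives
\begin{equation}\label{summable}
\sum_{\lambda\in\Lambda\cap\Gamma}(1+|\lambda|)^{-n}<\infty.
\end{equation}
In particular $\#(\Lambda\cap\Gamma\cap B(0,R))=o(R^n)$. So $\nu$ is also the limit of the logarithmic averages of $\nu_R'=R^{-n}\sum_{\lambda\in\Lambda\setminus\Gamma}\delta_{\lambda/R}$.

Choose a ball $D_2$ centered at $0$ such that $2D_2\subset D_1$ and $|\nabla\psi|\le\beta/2$ on $2D_2$. Fix $u\in C_c^\infty(\R^n)$, and for $z\in D_2$ put
$$
G_{z,R}(y)=R^{n/2}u(R(y-z)).
$$
We consider only $R$ so large that these functions are supported in $2D_2$. This does not affect the limits of logarithmic averages. Since $G_{z,R}=\chi G_{z,R}$, Plancherel's theorem in $z$ gives, for $\lambda\in\Gamma$,
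\begin{align*}
\int_{D_2}|\Ext G_{z,R}(\lambda)|^2dz&\le R^{-n}\int|\widehat u(-\eta/R)|^2\,|\Ext\chi(\lambda+(\eta,0))|^2d\eta\\
&\lesssim\min\{(1+|\lambda|)^{-n},R^{-n}\}.
\end{align*}
The first bound in the minimum uses \eqref{decay} and $|\lambda_{n+1}|\gtrsim|\lambda|$. The second uses $\int|\Ext\chi(\lambda+(\eta,0))|^2d\eta=\|\chi\|^2$. By \eqref{summable} and dominated convergence,
\begin{equation}\label{noescape}
\sum_{\lambda\in\Lambda\cap\Gamma}|\Ext G_{z,R}(\lambda)|^2\longrightarrow0\quad\text{in }L^1(D_2,dz)\qquad(R\to\infty).
\end{equation}

\smallskip
\noindent\textit{Step 3: the other frequencies.} We have $\sum_{\lambda\in\Lambda\setminus\Gamma}|\Ext G_{z,R}(\lambda)|^2=\int F_{z,R}\,d\nu_R'$, where
$$
F_{z,R}(\xi)=\Big|\int u(y)e^{-2\pi iR\,\xi\cdot(\gamma(z+y/R)-\gamma(z))}dy\Big|^2\longrightarrow|\widehat u(D\gamma(z)^T\xi)|^2
$$
locally uniformly in $\xi$. For $\xi\notin\Gamma$, the gradient of the phase has size $\gtrsim|\xi'|\gtrsim|\xi|$, and its higher derivatives are $O(|\xi|)$. Hence $F_{z,R}(\xi)\lesssim(1+|\xi|)^{-n-1}$ outside $\Gamma$, uniformly in $R$. By \eqref{growth}, the tails of $\int F_{z,R}\,d\nu'_R$ are uniformly small. The logarithmic averages of these integrals therefore converge along $T_k$ to $\int|\widehat u|^2dm_z$, where $m_z$ is the image of $\nu$ under $D\gamma(z)^T$. Also $m_z(B(0,t))\lesssim t^n$, because $|D\gamma(z)^T\xi|\gtrsim|\xi|$ on $\supp\nu$.

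\smallskip
\noindent\textit{Step 4: conclusion.} Along a subsequence of $T_k$, the logarithmic averages of the sums in \eqref{noescape} tend to zero for almost every $z$. At Lebesgue points of $q$ we have $\int|G_{z,R}|^2q\to q(z)\|u\|^2$. Averaging \eqref{local}, we obtain
$$
Aq(z)\|u\|^2\le\int|\widehat u|^2dm_z\le Bq(z)\|u\|^2\qquad\text{for almost every }z\in D_2.
$$
Apply this to the countably many functions $u(y)=t^{n/2}h(ty)e^{2\pi i\eta\cdot y}$ with $t>0$ and $\eta$ rational. For almost every $z$, the continuous functions $m_z*t^{-n}|\widehat h(\cdot/t)|^2$ then lie between $Aq(z)$ and $Bq(z)$. Letting $t\to0$ gives $Aq(z)\Leb\le m_z\le Bq(z)\Leb$.

Finally, let $x=\gamma(z)$. Then $D\gamma(z)^T=D\gamma(z)^TP_x$, and $D\gamma(z)^T:T_x\to\R^n$ has Jacobian $j(z)$. Since $j(z)q(z)=1/\varphi(x)$, the last inequality is \eqref{T}. Countably many sets $\gamma(\operatorname{int}D_2)$ cover the regular points, so the proof is complete.
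\end{proof}

\medskip

The sufficiency requires neither curvature nor regularity, provided that the normals avoid $\supp\rho$.

\begin{theorem}\label{suff}
Let $M$ be any smooth hypersurface and let $\mu$ have compact support $K\subset M$. Suppose that \eqref{T} holds and that $\pm N(x)\notin\supp\rho$ for $\mu$-almost every $x$. Then $\mu$ admits a Fourier frame.
\end{theorem}

The normals may accumulate on $\supp\rho$, and $\varphi$ may tend to zero there. We first smooth $\nu_\rho$ to a weight that satisfies the upper frame inequality. This weight satisfies the lower inequality apart from a sequence of finite-dimensional subspaces, which we then handle with Proposition \ref{fill}.

After changing $A$ and $B$, we may assume that $\rho$ is an even probability measure. Write $\nu=\nu_\rho$, $V=V_\rho\ge1$ and $w=V\circ N$, and put
$$
d(v)=\min_{\omega\in\supp\rho}|P_v\omega|.
$$
The function $V$ is smooth on the open set $\{d>0\}$. Choose a Borel set $E\subset K\cap\{\varphi>0\}$ of full $\mu$-measure on which
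\begin{equation}\label{onE}
d(N(x))>0,\qquad1/\varphi(x)\asymp w(x),\qquad P_x\nu\asymp w(x)\Leb.
\end{equation}
Let $H=L^2(E,w\,d\sigma)$, and note that $\|g\|\le\|g\|_H$.

Let $\epsilon=1/(100(2n+3))$, and let $R_{J+1}=R_J^2$ for $J\ge0$, with $R_0$ large. The intervals $I_J=[R_J^{-2\epsilon},R_J^{-\epsilon}]$ have disjoint interiors. Fix a smooth radial probability density $\Phi$ supported in the unit ball of $\R^{n+1}$, put $\Phi_t=t^{-n-1}\Phi(\cdot/t)$, and define
$$
W_J(\xi)=\frac1{\log R_J}\int_{I_J}\int_{R_J\le|\zeta|\le R_J^4}\Phi_{\delta|\zeta|}(\xi-\zeta)\,d\nu(\zeta)\,\frac{d\delta}\delta.
$$
Only $|\zeta|\asymp|\xi|$ contributes, and $\nu(B(0,r))=r^n/n$. So, for $l\le n+2$,
$$
|\nabla^lW_J(\xi)|\lesssim R_J^{2\epsilon(2n+3)}|\xi|^{-1-l}=R_J^{1/50}|\xi|^{-1-l}.
$$
Hence every $W_J$ is $R_J$-admissible once $R_0$ is large enough. Put $Q=\sum_{J\ge0}Q_{W_J}$.

\begin{Lem}\label{xray}
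There are $c,C>0$ such that the following hold for all $v\in N^\pm(E)$.

(i) $XW_J(v,\eta)\le CV(v)$ for all $J$ and $\eta$.

(ii) $\sum_J\sup\{XW_J(v,\eta):|\eta|\le R_J^{1/2}\}\le CV(v)$.

(iii) If $d(v)\ge d_0>0$ and $J$ is large enough in terms of $d_0$, then $XW_J(v,\eta)\ge cV(v)$ for $2R_J\le|\eta|\le R_J^{7/2}$.
\end{Lem}

\begin{proof}
Write $R=R_J$ and $\Psi_t=X\Phi_t(v,\cdot)$. This is a probability density on $v^\perp$, supported in $\{|\eta|\le t\}$ and bounded by $Ct^{-n}$. The substitution $t=\delta|\zeta|$ gives
\begin{align}
XW_J(v,\eta)&=\frac1{\log R}\int_{I_J}\int_{R\le|\zeta|\le R^4}\Psi_{\delta|\zeta|}(\eta-P_v\zeta)\,d\nu(\zeta)\,\frac{d\delta}\delta\label{X1}\\
&=\frac1{\log R}\int_1^{R^4}\int_{Z_t}\Psi_t(\eta-P_v\zeta)\,d\nu(\zeta)\,\frac{dt}t,\label{X2}
\end{align}
where $Z_t=\{\zeta:R\le|\zeta|\le R^4,\ t/|\zeta|\in I_J\}$. By \eqref{onE}, $\Psi_t*P_v\nu\asymp V(v)$. So (i) follows from \eqref{X2}.

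If $|\eta|\le R^{1/2}$, then $|\eta|\le\delta|\zeta|$ in \eqref{X1}, and the integrand vanishes unless $|P_v\zeta|\le2\delta|\zeta|$. In polar coordinates we get
$$
XW_J(v,\eta)\lesssim\int_{I_J}\delta^{-n}\rho\{\omega:|P_v\omega|\le2\delta\}\,\frac{d\delta}\delta.
$$
The same integral over $(0,\infty)$ equals $2^nV(v)/n$. This proves (ii).

For (iii), let $2R^{-2\epsilon}|\eta|/d_0\le t\le R^{-\epsilon}|\eta|/2$. If $\zeta\in\supp\nu$ and $|\eta-P_v\zeta|\le t$, then $|\eta|/2\le|\zeta|\le2|\eta|/d_0$. Hence $\zeta\in Z_t$ when $R$ is large. For these $t$, the inner integral in \eqref{X2} is therefore $\Psi_t*P_v\nu(\eta)\gtrsim V(v)$. Their logarithmic measure is $\log(d_0R^\epsilon/4)$, which exceeds $\frac\epsilon2\log R$ for large $R$.
\end{proof}

\begin{Lem}\label{upper}
$Q(g)\lesssim\|g\|_H^2$ for all $g\in H$.
\end{Lem}

\begin{proof}
Splitting $g$ into finitely many pieces, we may assume that it is supported in a patch. Then $G$ vanishes outside $Y=D\cap\gamma^{-1}(E)$. Write $p_J=p_{W_J}$ and $S_J=S_{R_J}$. By Proposition \ref{packet}(ii), it suffices to bound $\sum_J\iint p_J|S_JG|^2$. Let $B_J=\{R_J^{1/2}<|\eta|\le4R_J^4\}$.

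We first treat $\eta\notin B_J$. The function $b_J(z)=\sup_{\eta\notin B_J}p_J(z,\eta)$ has Lipschitz constant $O(R_J^{1/12})$. Since $p_J=0$ for $|\eta|>4R_J^4$, Lemma \ref{xray}(ii) gives $\sum_Jb_J\lesssim w\circ\gamma$ on $Y$. The window $h_{R_J}$ has radius $R_J^{-1/4}$, so \eqref{marg} gives
$$
\sum_J\iint_{\eta\notin B_J}p_J|S_JG|^2\le\sum_J\int(b_J+CR_J^{-1/6})|G|^2\lesssim\|g\|_H^2.
$$

For $\eta\in B_J$, put
$$
u_J(z)=\max_{i\le J}\sup_\eta p_i(z,\eta),\qquad u_{-1}=0,\qquad a_i=(u_i-u_{i-1})^{1/2}.
$$
Then $p_J\le\sum_{i\le J}a_i^2$, and Lemma \ref{xray}(i) gives $\sum_ia_i^2\lesssim w\circ\gamma$ on $Y$. For $i\le J$, the function $a_i^2$ has Lipschitz constant $O(R_J^{1/12})$. Hence $|a_i(y)-a_i(z)|^2\lesssim R_J^{-1/6}$ when $|y-z|\le R_J^{-1/4}$. By Plancherel's theorem in $\eta$,
$$
\iint|a_i(z)S_JG(z,\eta)-S_J(a_iG)(z,\eta)|^2dz\,d\eta\lesssim R_J^{-1/6}\|G\|^2.
$$
Together with \eqref{marg}, this yields
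$$
\iint_{\eta\in B_J}p_J|S_JG|^2\le2\sum_{i\le J}\int(\mathbf 1_{B_J}*\kappa_{R_J})|\widehat{a_iG}|^2+C(J+1)R_J^{-1/6}\|G\|^2.
$$
Now $\mathbf 1_{B_J}*\kappa_{R_J}\le1$, and it is $O(R_J^{-1})$ outside $\{R_J^{1/2}/2\le|\eta|\le5R_J^4\}$. These annuli have bounded overlap, so $\sum_J\mathbf 1_{B_J}*\kappa_{R_J}\lesssim1$. Summing over $J$, we get the bound $C\sum_i\|a_iG\|^2+C\|G\|^2\lesssim\|g\|_H^2$.
\end{proof}

\begin{Lem}\label{ess}
There is $c_0>0$ with the following property. If $d_0>0$, the functions $g_k\in H$ vanish outside $\{d\circ N\ge d_0\}$, and $g_k\to0$ weakly, then
$$
\liminf_{k\to\infty}\big(Q(g_k)-c_0\|g_k\|_H^2\big)\ge0.
$$
\end{Lem}

\begin{proof}
The function $w$ is continuous on the compact set $K_0=K\cap\{d\circ N\ge d_0\}$. Choose a partition $\{\chi_i\}$ of $K_0$ and numbers $w_i$ with $w_i\le w\le2w_i$ on $K_0\cap\supp\chi_i$. Let $G_{i,k}$ correspond to $\chi_ig_k$ in its patch, and let $B_J'=\{R_J^{3/2}\le|\eta|\le R_J^{7/2}\}$.

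If $S_{R_J}G_{i,k}(z,\cdot)\ne0$, then $z$ is within $R_J^{-1/4}$ of a point $y\in D$ with $\gamma(y)\in E\cap K_0\cap\supp\chi_i$. By Lemma \ref{xray}(iii), \eqref{symbol} and the Lipschitz bound in Proposition \ref{packet}, for large $J$ we then have
$$
p_{W_J}(z,\eta)\ge cw_i-CR_J^{-1/6}\qquad(\eta\in B_J'),
$$
with $c>0$ independent of $d_0$ and of the patch. Also, for large $J$, $\mathbf 1_{B'_J}*\kappa_{R_J}\ge1/2$ on $\{2R_J^{3/2}\le|\eta|\le2R_{J+1}^{3/2}\}$. We keep only the terms $J\ge J_0$ in $Q$ and apply Proposition \ref{packet} and \eqref{marg}. For every large $J_0$ this gives
$$
Q(g_k)\ge\frac c2\sum_iw_i\int_{|\eta|\ge2R_{J_0}^{3/2}}|\widehat{G_{i,k}}|^2d\eta-C'R_{J_0}^{-1/6}\|g_k\|^2,
$$
with $C'$ independent of $J_0$ and $k$.

The functions $G_{i,k}$ have a fixed compact support and tend to zero weakly. So $\widehat{G_{i,k}}\to0$ in $L^2$ of every ball. Moreover $\sum_iw_i\|G_{i,k}\|^2\ge\frac12\|g_k\|_H^2$. Letting $k\to\infty$ and then $J_0\to\infty$ proves the lemma with $c_0=c/4$.
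\end{proof}

For $m\ge1$, let $\Omega_m=\{2^{-m}<d\le2^{-m+1}\}\subset S^n$, and let $H_m$ be the subspace of functions in $H$ that vanish outside $\{N\in\Omega_m\}$. Then $H=\bigoplus_mH_m$.

\begin{Lem}\label{finite}
There are finite-dimensional subspaces $L_m\subset H_m$, with orthogonal projections $\pi_m:H\to L_m$, and a constant $C_1$ such that
\begin{equation}\label{defect}
\|g\|_H^2\le C_1\Big(Q(g)+\sum_m\|\pi_mg\|_H^2\Big)\qquad(g\in H).
\end{equation}
\end{Lem}

\begin{proof}
Fix numbers $c_0>c_1>c_2>\dots>c_0/2$. We choose $L_m$ inductively so that $Q(g)\ge c_m\|g\|_H^2$ on $Y_m=\bigoplus_{i\le m}(H_i\ominus L_i)$, starting from $Y_0=\{0\}$.

Suppose that no choice of $L_m$ works. Trying the span of the first $k$ vectors of an orthonormal basis of $H_m$, we find unit vectors $g_k=y_k+z_k$ such that $y_k\in Y_{m-1}$, $z_k\in H_m$, $z_k\to0$ weakly, and $Q(g_k)<c_m$. Along a subsequence, $g_k$ converges weakly to some $y\in Y_{m-1}$. The form $Q$ is bounded by Lemma \ref{upper}, so $Q(g_k)=Q(y)+Q(g_k-y)+o(1)$. By the induction hypothesis and Lemma \ref{ess},
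$$
\liminf Q(g_k)\ge c_{m-1}\|y\|_H^2+c_0(1-\|y\|_H^2)\ge c_{m-1}>c_m.
$$
This contradiction completes the induction.

Put $\pi=\sum_m\pi_m$. By continuity of $Q$, we have
$$
\frac{c_0}2\|g-\pi g\|_H^2\le Q(g-\pi g)\le2Q(g)+2Q(\pi g).
$$
Now \eqref{defect} follows from Lemma \ref{upper}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{suff}]
Choose smooth even functions $f_m$ on $S^n$, supported in $\{2^{-m-1}<d<2^{-m+2}\}$, with $0\le f_m\le V$ and $f_m=V$ on $\Omega_m$. Then $\sum f_m\le3V$. Choose $\varepsilon_m>0$ with $\sum\varepsilon_m\le1$ and $4C_1\sum\varepsilon_m^2\le1$.

Strong convergence is uniform on the unit ball of the finite-dimensional space $L_m$. So Proposition \ref{fill} provides a weight $U_m=W_R^{f_m}$, with $R\ge m$, whose operator $F^{(m)}$ satisfies
$$
F^{(m)}\le f_m\circ N+\varepsilon_m,\qquad\|F^{(m)}u-(f_m\circ N)u\|\le\varepsilon_m\|u\|_H\quad(u\in L_m).
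$$
The weight $W=\sum_JW_J+\sum_mU_m$ is locally integrable. The first inequality gives $\sum_mQ_{U_m}(g)\le4\|g\|_H^2$. Hence $Q_W(g)\lesssim\|g\|_H^2$ by Lemma \ref{upper}.

For the lower bound, let $u\in L_m$ with $\|u\|_H=1$. Then $wu=(f_m\circ N)u$ and $Q_{U_m}(u)\le2$. By the Cauchy--Schwarz inequality for $Q_{U_m}$,
$$
|\langle g,u\rangle_H|\le|\langle g,F^{(m)}u\rangle_{L^2(\sigma)}|+\varepsilon_m\|g\|\le\big(2Q_{U_m}(g)\big)^{1/2}+\varepsilon_m\|g\|_H.
$$
Therefore $\|\pi_mg\|_H^2\le4Q_{U_m}(g)+2\varepsilon_m^2\|g\|_H^2$. We insert this in \eqref{defect} and absorb the last terms, to get $\|g\|_H^2\le8C_1Q_W(g)$. Since $w\asymp1/\varphi$ on $E$, Proposition \ref{disc} completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $\mu$ be regular. The necessity is Theorem \ref{nec}. Conversely, assume \eqref{T} and let $x$ be a regular point. Near $x$, the Gauss map is a diffeomorphism and $1/\varphi$ is essentially bounded. By \eqref{pot}, $V_\rho$ is essentially bounded near $N(x)$. So $\pm N(x)\notin\supp\rho$ by Lemma \ref{vanish}, and Theorem \ref{suff} applies.

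If $M$ is a hyperplane, we may take $M=\R^n\times\{0\}$. Then \eqref{pot} shows that \eqref{T} implies $\varphi\asymp1$ $\mu$-almost everywhere. The converse holds with $\nu_\rho$ equal to Lebesgue measure on $M$. The exponentials on $\R^{n+1}$ restrict to those on $\R^n$, and repetitions can be deleted as in Proposition \ref{disc}. So this case is \cite[Theorem 1.1]{Lai}.
\end{proof}

\section{\bf Curves, domains and closed hypersurfaces}

Once $\rho$ is given, we call $x$ \textit{good} if $0<\varphi(x)<\infty$ and the inequalities in \eqref{T} hold at $x$.

\begin{proof}[\bf Proof of Corollary \ref{curve}]
Neither condition is lost when $\rho$ is replaced by its even part. For even $\rho$ and $n=1$, the measure $P_x\nu_\rho$ has the constant density $\frac12\int|\omega\cdot\tau(x)|^{-1}d\rho(\omega)=\frac12V_\rho(N(x))$ whenever this is finite. So \eqref{T} is equivalent to \eqref{pot}, which is the stated condition.
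\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{domain}]
Since $\sigma(\partial K)=0$, the measure $\mu$ is regular. Put $Z=N^\pm(K)$.

Suppose that $\varphi$ is bounded and $Z$ contains no great circle. By compactness, there is $c>0$ such that every great circle has a point at distance more than $c$ from $Z$. Let $f=(\dist(\cdot,Z)-c)_+$ and $d\rho=f\,d\omega$. Then $\nu_\rho$ has density $W(\xi)=f(\xi/|\xi|)/|\xi|$. For $v\in Z$, the function $XW(v,\eta)$ is homogeneous of degree $0$ in $\eta$. It is continuous on the compact set $\{(v,\eta):v\in Z,\ \eta\perp v,\ |\eta|=1\}$, because only a bounded range of $t$ contributes to it. It is positive there, because the even function $f$ is not identically zero on the great circle through $v$ and $\eta$. Hence \eqref{T} holds, and $\mu$ admits a Fourier frame.

Conversely, suppose that $\mu$ admits a Fourier frame, and take $\rho$ from Theorem \ref{main}. By \eqref{pot}, $\varphi$ is essentially bounded. So there are $a,b>0$ such that
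\begin{equation}\label{unif}
a\Leb\le P_x\nu_\rho\le b\Leb
\end{equation}
for almost every $x\in K$. By Lemma \ref{vanish}, the open set $N^\pm(\operatorname{int}K)$ is disjoint from $\supp\rho$.

We claim that \eqref{unif} holds at every $x\in K$. Since the boundary is Lipschitz, there are $c>0$, radii $r_k\to0$ and points $x_k$ satisfying \eqref{unif} such that $|x_k-x|\le r_k$ and $M\cap B(x_k,cr_k)\subset\operatorname{int}K$. Orient $M$ near $x$, and put $v=N(x)$ and $v_k=N(x_k)$. The Gauss map is a diffeomorphism near $x$. So $|v_k-v|\lesssim r_k$, while $|P_{v_k}\omega|\gtrsim r_k$ for $\omega\in\supp\rho$. It follows that
$$
|P_v\xi|\lesssim|P_{v_k}\xi|\qquad(\xi\in\supp\nu_\rho).
$$
For $F\in C_c(\R^{n+1})$, the functions $F\circ P_{v_k}$ are thus dominated on $\supp\nu_\rho$ by a multiple of the indicator of a fixed cylinder $\{|P_v\xi|\le t\}$. This cylinder has finite measure, since $V_\rho(v)\le\liminf V_\rho(v_k)<\infty$ by Fatou's lemma. By dominated convergence, $P_{v_k}\nu_\rho\to P_v\nu_\rho$ vaguely. This proves the claim.

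Now suppose that $Z$ contains the unit circle of a two-dimensional subspace $\Pi$. Write $\xi=\xi_1+\xi_2$ with $\xi_1\in\Pi$ and $\xi_2\perp\Pi$. For a unit vector $\theta\in\Pi$, apply \eqref{unif} at a point whose normal lies in $\Pi$ and is orthogonal to $\theta$. We get
$$
\nu_\rho\{|\xi_1\cdot\theta|\le R,\ |\xi_2|\le1\}\asymp R,
$$
uniformly in $\theta$ and $R$. Averaging over $\theta$ and dividing by $R$ gives
$$
\int_{|\xi_2|\le1}\min\Big\{\frac1R,\frac1{|\xi_1|}\Big\}\,d\nu_\rho(\xi)\asymp1\qquad(R\ge1).
$$
The integral is finite for $R=1$, so it tends to zero as $R\to\infty$ by dominated convergence. This is a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{closed}]
(i) Let $U$ be an open neighborhood of the great circle that is covered by $N^\pm(O)$ up to a null set. Let $O'$ be the open set of points of $O$ with nonzero Gaussian curvature. By Sard's theorem, $N^\pm(O')$ still contains almost all of $U$. In particular, $\mu|_{O'}$ is a nonzero regular measure.

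A Fourier frame for $\mu$ would also be one for $\mu|_{O'}$, and Theorem \ref{nec} would give a measure $\rho$. The Gauss map sends null sets to null sets, so almost every $v\in U$ is normal at a good point of $O'$. By \eqref{pot} and Lemma \ref{vanish}, $\rho(U)=0$. Choose such a $v$ so close to the given circle that, for some unit vector $\theta\perp v$, the great circle through $v$ and $\theta$ lies in $U$. The same is then true for all unit vectors of $v^\perp$ near $\theta$. Hence $P_v\nu_\rho$ vanishes on a neighborhood of $\theta$, which contradicts \eqref{T}.

If $M$ is closed, every linear function attains its maximum on $M$. So $N^\pm(M)=S^n$, and the above applies to $\sigma$.

(ii) Choose $\rho$ on $S^n\cap e^\perp$ so that $\nu_\rho$ is Lebesgue measure on $e^\perp$. Wherever $e\cdot N(x)\ne0$, we have $|e\cdot N(x)|\,P_x\nu_\rho=\Leb$ and $\pm N(x)\notin\supp\rho$. So Theorem \ref{suff} applies. By Fubini's theorem, $\sigma\{e\cdot N=0\}=0$ for almost every $e$.
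\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{sphere}]
For $\alpha=1$, Theorem \ref{closed}(ii) gives a Fourier frame on the sphere, and hence on the hemisphere.

Conversely, both measures are regular. If one of them admits a Fourier frame, then $V_\rho(v)\asymp|v_{n+1}|^{-\alpha}$ almost everywhere on $S^n$, by \eqref{pot} and the evenness of $V_\rho$. By Lemma \ref{vanish}, the nonzero measure $\rho$ is carried by the equator. For $\omega$ on the equator and $0<t<1$, the mean of $|P_v\omega|^{-n}$ over $\{v_{n+1}=t\}$ equals $1/t$ if $n=1$. If $n\ge2$, it is comparable to
$$
\int_0^1\frac{s^{n-2}\,ds}{(t^2+s^2)^{n/2}}\asymp\frac1t.
$$
Hence $t^{-\alpha}\asymp t^{-1}$ for almost every $t\in(0,1)$, and so $\alpha=1$.
\end{proof}

\section{\bf Remarks and open questions}

In Theorem \ref{nec} the constants in \eqref{T} are the frame bounds themselves. So $\varphi(x)/\varphi(x')\le B/A$ whenever $x$ and $x'$ are good points with parallel tangent planes. This is the curved counterpart of the bound $\operatorname{ess\,sup}\varphi/\operatorname{ess\,inf}\varphi\le B/A$ of Dutkay and Lai \cite{DL}.

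On a segment, Lai's theorem prevents the density from tending to zero at a point. On a circular arc, exactly one order of vanishing is allowed at an interior point.

\begin{Example}
Let $\alpha>-1$. The measure $|t|^\alpha dt$ on the arc $\{(\cos t,\sin t):|t|\le1\}$ admits a Fourier frame if and only if $\alpha\in\{0,1\}$.
\end{Example}

\begin{proof}
For $\alpha=0$ and $\alpha=1$, apply Corollary \ref{curve} with a point mass at $(0,1)$ and at $(1,0)$ respectively. Conversely, by \eqref{pot} and Lemma \ref{vanish}, $\rho$ vanishes on $\{\pm(\cos t,\sin t):0<|t|<1\}$. Near $t=0$ we thus have $V_\rho=c/|\sin t|+O(1)$ for some $c\ge0$, and also $V_\rho\ge\rho(S^1)>0$. So $\alpha=1$ if $c>0$, and $\alpha=0$ if $c=0$.
\end{proof}

On a curved hypersurface, Theorem \ref{main} does not cover densities such as the indicator of a nowhere dense set of positive measure. Regularity was used to obtain \eqref{noescape} and to keep the normals out of $\supp\rho$.

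\medskip
\noindent\textbf{Q1:} Which arbitrary densities $\varphi\in L^1(\sigma)$ on the sphere give measures that admit a Fourier frame?
\medskip

Condition \eqref{T} makes sense for a $k$-dimensional submanifold, with $\nu_\rho$ homogeneous of degree $k$. Our proof of necessity, however, relies on nondegenerate stationary phase.

\medskip
\noindent\textbf{Q2:} What is the criterion in higher codimension, or on nonflat hypersurfaces whose Gaussian curvature vanishes identically?
\medskip

Finally, the frames obtained from Proposition \ref{disc} are not explicit, and we have no control on their redundancy.

\medskip
\noindent\textbf{Q3:} Does $|x_{n+1}|\,d\sigma$ on $S^n$ admit a Riesz basis of exponentials?

\begin{thebibliography}{BGNO}

\bibitem[AH]{AH} {\sc S. Agmon and L. H\"ormander}, {\it Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math., 30 (1976), 1--38.

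\bibitem[BGNO]{BGNO} {\sc J. Bennett, S. Guti\'errez, S. Nakamura and I. Oliveira}, {\it A phase-space approach to weighted Fourier extension inequalities}, arXiv:2406.14886.

\bibitem[Ca]{Ca} {\sc H. Cairo}, {\it A counterexample to the Mizohata--Takeuchi conjecture}, arXiv:2502.06137.

\bibitem[CF]{CF} {\sc A. C\'ordoba and C. Fefferman}, {\it Wave packets and Fourier integral operators}, Comm. Partial Differential Equations, 3 (1978), 979--1005.

\bibitem[CL]{CL} {\sc X. Chen and B. Liu}, {\it Fourier frames on smooth surfaces with nonvanishing Gaussian curvature}, arXiv:2507.05777.

\bibitem[DHW]{DHW} {\sc D. Dutkay, D. Han and E. Weber}, {\it Continuous and discrete Fourier frames for fractal measures}, Trans. Amer. Math. Soc., 366 (2014), 1213--1235.

\bibitem[DL]{DL} {\sc D. Dutkay and C.-K. Lai}, {\it Uniformity of measures with Fourier frames}, Adv. Math., 252 (2014), 684--707.

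\bibitem[DLT]{DLT} {\sc J. de Dios Pont, L. Liehr and M. A. Taylor}, {\it Cantor measures with odd base do not admit Fourier frames}, arXiv:2607.08656.

\bibitem[DS]{DS} {\sc R. J. Duffin and A. C. Schaeffer}, {\it A class of nonharmonic Fourier series}, Trans. Amer. Math. Soc., 72 (1952), 341--366.

\bibitem[FL]{FL} {\sc S. Fan and B. Liu}, {\it Lower bounds for parameter-dependent oscillatory integrals and Fourier frames on hypersurfaces}, arXiv:2610.04799.

\bibitem[FS]{FS} {\sc D. Freeman and D. Speegle}, {\it The discretization problem for continuous frames}, Adv. Math., 345 (2019), 784--813; arXiv:1611.06469.

\bibitem[ILLW]{ILLW} {\sc A. Iosevich, C.-K. Lai, B. Liu and E. Wyman}, {\it Fourier frames for surface-carried measures}, Int. Math. Res. Not., 2022, no. 3, 1644--1665.

\bibitem[Lai]{Lai} {\sc C.-K. Lai}, {\it On Fourier frame of absolutely continuous measures}, J. Funct. Anal., 261 (2011), 2877--2889.

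\bibitem[Lev]{Lev} {\sc N. Lev}, {\it Fourier frames for singular measures and pure type phenomena}, Proc. Amer. Math. Soc., 146 (2018), 2883--2896.

\bibitem[NOU]{NOU} {\sc S. Nitzan, A. Olevskii and A. Ulanovskii}, {\it Exponential frames on unbounded sets}, Proc. Amer. Math. Soc., 144 (2016), 109--118.

\bibitem[St]{St} {\sc E. M. Stein}, {\it Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
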